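\documentclass[11pt]{article}
\usepackage{amsfonts, amsmath, amssymb, amsthm, enumitem}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[square,numbers]{natbib}
\usepackage[a4paper, margin=2.4cm]{geometry}
\usepackage{xcolor}
\usepackage[hidelinks]{hyperref}

\definecolor{theme}{RGB}{170, 0, 0}
\newcommand{\define}[1]{{\color{theme}\textit{#1}}}
\DeclareMathOperator{\bigo}{\mathcal{O}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\score}{sc}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
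\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{\bf On Universal Point Sets for Planar and Tree-Like Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
De Fraysseix, Pach and Pollack~[\textit{Combinatorica} 1990] showed that one set of $\bigo(n^2)$ points supports a crossing-free straight-line drawing of every $n$-vertex planar graph. Whether $\bigo(n)$ points suffice has been open ever since. Gordon~[2026] reduced the upper bound to $n^{1+o(1)}$, while the best lower bound has been $(1.293-o(1))n$.

We prove that $n\,2^{\Omega(\sqrt{\log n})}$ points are necessary. In particular, universal point sets of linear size do not exist, and neither do those of size $n(\log n)^{\bigo(1)}$. The bound is tight up to the constant in the exponent.

The lower bound already holds for planar graphs of treewidth $3$. Thus the $\bigo(n\log n)$ bound on universal graphs for trees, which extends both to graphs of bounded treewidth and to straight-line drawings of trees, does not extend in the two directions at once.
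\end{abstract}

\section{Introduction}

A \define{drawing} of a graph $G$ \define{on} a set $S\subseteq\RR^2$ maps the vertices of $G$ to distinct points of $S$ and the edges to line segments, so that no edge passes through a vertex and no two edges cross. The set $S$ is \define{$\mathcal{F}$-universal} for a family $\mathcal{F}$ of planar graphs if every graph in $\mathcal{F}$ has a drawing on $S$. More restrictively, a \define{geometric graph} is a graph whose vertices are points in the plane and whose edges are segments, which may cross. It is \define{$\mathcal{F}$-universal} if it contains a drawing of every graph in $\mathcal{F}$.

Without the geometry, universality for trees and tree-like graphs is well understood. \citet{CG} constructed an $n$-vertex graph with $\bigo(n\log n)$ edges that contains every $n$-vertex tree; see \cite{FHT,KKKW} for a correction to their proof. The leading constant was improved by \citet{KKKW} and by \citet{BPP}, and the optimum is now known to be $(1+o(1))n\ln n$~\cite{Trees26}. \citet{KKKW} also showed that $\bigo(n)$ vertices and $\bigo(n\log n)$ edges suffice for the $n$-vertex graphs of any fixed treewidth. In another direction, \citet{FHT} proved that the Chung--Graham bound for trees is attained by a geometric graph.

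For geometric universality beyond trees, the first question is how many points are needed. Let \define{$u(n)$} be the minimum size of a point set that is universal for the $n$-vertex planar graphs. Let \define{$u_3(n)$} be the corresponding minimum for the $n$-vertex planar graphs of treewidth at most $3$. Whether $u(n)=\bigo(n)$ is one of the oldest questions in graph drawing, and is part of Problem~45 of The Open Problems Project~\cite{TOPP}.

The grid drawings of \citet{FPP} and \citet{Schnyder} give $u(n)=\bigo(n^2)$. \citet{BCDE} improved this to $n^2/4-\Theta(n)$ through a connection with permutation patterns, and \citet{FT} showed that $u_3(n)=\bigo(n^{3/2}\log n)$. Recently, \citet{Gordon} proved that $u(n)\leq n^{1+o(1)}$. Lower bounds have moved much less: from $1.098n$ \cite{CK}, to $1.235n$ \cite{Kurowski}, to the bound of \citet{SSS} below. To our knowledge, the state of the art is
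\begin{align}\label{eq:known}
(1.293-o(1))\,n\leq u_3(n)\leq u(n)\leq n^{1+o(1)}\;.
\end{align}
In Section~\ref{sec:lower}, we prove a superlinear lower bound.

\begin{theorem}\label{thm:lower}
There is a constant $c>0$ such that $u_3(n)\geq n\,2^{c\sqrt{\log n}}$ for all sufficiently large $n$.
\end{theorem}

So the $o(1)$ in the exponent in \eqref{eq:known} cannot be removed, and the factor $n^{o(1)}$ cannot be made polylogarithmic. In fact, Theorem~\ref{thm:lower} has the correct form. In Section~\ref{sec:upper} we give a short version of Gordon's approach, for which we claim no novelty, that yields $u(n)\leq n\,2^{\bigo(\sqrt{\log n})}$. The two bounds combine as follows.

\begin{theorem}\label{thm:tight}
Both $u(n)$ and $u_3(n)$ equal $n\,2^{\Theta(\sqrt{\log n})}$.
\end{theorem}

We return to geometric graphs in Section~\ref{sec:geometric}. For planar graphs of treewidth $3$, universal geometric graphs need $n\,2^{\Omega(\sqrt{\log n})}$ vertices and edges, so the treewidth theorem of \citet{KKKW} has no geometric counterpart.

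\section{Preliminaries}\label{sec:prelim}

We write \define{$\log$} for $\log_2$, \define{$[k]$} for $\{1,\dots,k\}$, and \define{$|G|$} for the order of a graph $G$. A point is \define{inside} a triangle if it lies in its interior. Point sets need not be in general position.

To \define{stack} a vertex in a triangular inner face of a plane graph is to add a vertex in that face, adjacent to its three corners. A \define{stacked triangulation} is a plane graph obtained from a triangle by repeated stacking. Such a graph has treewidth at most $3$, and if it has $n$ vertices then it has $2n-5$ inner faces. A drawing of a stacked triangulation is \define{rooted} if the initial triangle bounds the outer face. A triangulation has a unique embedding in the sphere, up to reflection. Hence, in a rooted drawing, every stacked vertex lies inside the triangle in which it was stacked.

To \define{insert} a stacked triangulation $G$ in an inner face $abc$, stack $a'$ in $abc$, then $b'$ in $a'bc$, then $c'$ in $a'b'c$, and identify the face $a'b'c'$ with the initial triangle of $G$. This adds $|G|$ vertices. A rooted drawing of the resulting stacked triangulation contains a rooted drawing of $G$ with every vertex inside $abc$.

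We use the following case of the bound on sign patterns that goes back to \citet{Warren}; see \cite[Theorem~6.2.1]{Matousek}.

\begin{theorem}\label{thm:signs}
Let $t\geq d\geq2$, and let $p_1,\dots,p_t$ be real polynomials of degree at most $2$ in $d$ variables. As $x$ ranges over $\RR^d$, the vector of signs of $p_1(x),\dots,p_t(x)$ takes at most $(100t/d)^d$ values in $\{-,0,+\}^t$.
\end{theorem}

Let \define{$\Ent$} denote Shannon entropy in bits. The next lemma is a weak entropy form of an inequality of \citet{KT}. It is trivial with $\frac32$ in place of $\frac{11}{7}$, and any constant larger than $\frac32$ would serve our purpose.

\begin{lemma}\label{lem:entropy}
Let $R$ be a finite set, let $Y:R\to[3]$ be a random function, and let $A_s:=Y^{-1}(s)$. Then for every random variable $\tau$ with finitely many values,
\[\Ent(A_1\mid\tau)+\Ent(A_2\mid\tau)+\Ent(A_3\mid\tau)\geq\tfrac{11}{7}\,\Ent(Y\mid\tau)\;.\]
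\end{lemma}
\begin{proof}
First suppose that $|R|=1$ and $\tau$ is constant. Say $Y$ takes its values with probabilities $p_1\geq p_2\geq p_3$. Let $h$ be the binary entropy function, and let $h_s:=h(p_s)$. The function $h$ is concave and increasing on $[0,\frac12]$, and $h(\frac13)>\frac89$. Hence $h_2\geq\frac83\min\{p_2,\frac13\}\geq\frac43(p_2+p_3)$, and so
\[\Ent(Y)\leq h_1+p_2+p_3\leq h_1+\tfrac34h_2\;.\]
Any two of the sets $A_s$ determine $Y$, so also $\Ent(Y)\leq h_2+h_3$ and $\Ent(Y)\leq h_1+h_3$. Adding these three inequalities with coefficients $4,4,3$ gives $11\,\Ent(Y)\leq7(h_1+h_2+h_3)$.

In general, order $R$ and write $Y=(Y_1,Y_2,\dots)$. By the chain rule, and since conditioning does not increase entropy, $\Ent(A_s\mid\tau)\geq\sum_j\Ent(\mathbf{1}_{Y_j=s}\mid\tau,Y_1,\dots,Y_{j-1})$. Sum over $s$, apply the first case to each conditional distribution, and use the chain rule for $Y$.
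\end{proof}

\section{The Upper Bound}\label{sec:upper}

This section proves the upper bound in Theorem~\ref{thm:tight}, and is not used in the proof of Theorem~\ref{thm:lower}. The starting point is the following result.

\begin{theorem}[\citet{BCDE}]\label{thm:BCDE}
If a permutation of length $N$ contains every $213$-avoiding permutation of length $n$ as a pattern, then $u(n)\leq N+3$.
\end{theorem}

Following \citet{Gordon}, we pass from permutations to ordered rooted forests, and from forests to intervals. A \define{representation} of an ordered rooted forest assigns an interval to each vertex, so that the interval of a child lies in the interior of that of its parent, and siblings (and roots) receive disjoint intervals in left-to-right order.

A family of intervals defines a permutation: list them by increasing left endpoint and rank them by decreasing right endpoint, breaking ties arbitrarily. A $213$-avoiding permutation consists of its first entry, then all the larger entries, then all the smaller ones. Let these three parts correspond to the first root, its descendants, and the remaining trees. Recursively, this gives a forest each of whose representations defines the given permutation. So by Theorem~\ref{thm:BCDE}, it suffices to prove the following.

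\begin{lemma}\label{lem:intervals}
There is a family of $n\,2^{\bigo(\sqrt{\log n})}$ intervals that contains a representation of every ordered rooted forest on $n$ vertices.
\end{lemma}
\begin{proof}
Let $J:=\lceil\sqrt{\log(n+1)}\rceil$ and $B:=2^J$, so $n<B^J$. For $0\leq j<J$, take all intervals $[x-r,x+r]\subseteq[1,4^Jn]$ such that $x$ is a multiple of $B^j$ and $r\in[(4B)^{j+1}]$. In total there are at most $J\,16^JBn$ intervals.

A vertex has \define{level} $j$ if its subtree has at least $B^j$ and fewer than $B^{j+1}$ vertices. A forest has \define{width} at most $w$ if our family represents it within any $w$ consecutive integers of $[4^Jn]$. Widths add when forests are placed side by side. We show by induction on $j$ that an $s$-vertex forest with all levels less than $j$ has width at most $4^js$. The case $j=0$ is trivial, and the case $j=J$ proves the lemma.

Consider an $s$-vertex tree whose root has level $j$. Call a level-$j$ vertex \define{special} unless it has exactly one level-$j$ child, and let $p$ be the number of special vertices. At most $s/B^j$ level-$j$ vertices have no level-$j$ child, so $p\leq2s/B^j$. It is therefore enough to show, by induction on $p$, that the tree has width at most $2\cdot4^js+B^jp\leq4^{j+1}s$.

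Let $v_1,\dots,v_k$ be the path of level-$j$ vertices from the root to the first special vertex. Say the forest below $v_k$ has $s_0$ vertices. By induction, it has width at most $w_0:=2\cdot4^js_0+B^j(p-1)$. For $i<k$, let $s_i$ be the total order of the subtrees at the children of $v_i$ other than $v_{i+1}$. Give $v_1,\dots,v_k$ concentric intervals with radii $r_k:=\lfloor w_0/2\rfloor+1$ and $r_i:=r_{i+1}+4^js_i+1$. This leaves room for all the remaining subtrees. Moreover, $2r_1+B^j\leq2\cdot4^js+B^jp\leq(4B)^{j+1}$. So the radii are allowed, and within any $2r_1+B^j$ consecutive integers the centre can be chosen to be a multiple of $B^j$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

\subsection{Idea and Outline of the Proof}

The known lower bounds compare the number of stacked triangulations with the number of drawings on a given set. There are only $2^{\bigo(n)}$ unlabelled planar graphs, and a set of $Cn$ points has at least $C^n$ subsets of size $n$. So a direct count stops at a constant $C$.

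Instead, we show that a constant fraction of the points must be wasted at each of $\Omega(\sqrt{\log n})$ scales. Suppose that a random $m$-vertex stacked triangulation $G$ is unlikely to have a rooted drawing on any given set of $N$ points. We combine $W=2^{\bigo(\sqrt{\log n})}$ independent copies of $G$ into a random stacked triangulation $G'$. It has barely more than $Wm$ vertices, but it needs $(1+\delta)WN$ points, where $\delta>0$ is an absolute constant. There are three ingredients.

First, if $w$ copies of $G$ are arranged around a corner of a face, then with very high probability this face contains nearly $wN$ points or more in every drawing (Section~\ref{sec:hard}). On a set of only $(1+\delta)WN$ points, we can thus prescribe the number of points in each face, up to a small total error.

Second, consider a long path whose vertices are all adjacent to two vertices $a$ and $b$. Ordering the points by their angles at $a$ and at $b$ turns it into a monotone curve, as in the permutation model of \cite{BCDE,Gordon}. The prescribed numbers on the two sides of the path dictate the slope of this curve. We choose a slope that fluctuates slightly at every scale, and show that a small point set cannot follow such a curve (Section~\ref{sec:rough}). This argument has one exception. Points lying between the two ends of the path in both angular orders can be counted on either side, so the slope is not dictated if there are many of them. We call these points the kernel of the path. Kernels can be large, for example if all the points lie close to a line that separates $a$ from $b$.

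Third, we place three such paths in each face of a fixed triangulation, one for each side, and give the innermost faces random sizes. If all the kernels are large, then the innermost faces are cheap to describe. Theorem~\ref{thm:signs} and Lemma~\ref{lem:entropy} show that they are too cheap to record the random sizes (Section~\ref{sec:layouts}).

\subsection{Hard Triangulations}\label{sec:hard}

Let $\delta\in(0,\frac12)$ be a constant, whose value is chosen in Section~\ref{sec:construct}.

\begin{definition}
A random stacked triangulation $G$ with a fixed number of vertices is \define{$N$-hard} if, for every set $S$ of at most $N$ points, $G$ has a rooted drawing on $S$ with probability at most $\delta/6$.
\end{definition}

To \define{fill} an inner face $abc$ with \define{weight} $w$ (using $G$), let $c_0:=c$ and do the following for $i=1,\dots,w$. Stack a vertex $c_i$ in $abc_{i-1}$, and insert a new independent copy $G_i$ of $G$ in the face $ac_{i-1}c_i$. This adds $w(|G|+1)$ vertices. The next lemma uses the greedy scan that is standard in subsequence problems.

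\begin{lemma}\label{lem:fill}
Let $G$ be $N$-hard and let $S$ be a finite point set. Fix three points of $S$ that span a triangle with fewer than $(1-\delta)wN$ points of $S$ inside. Then, with probability at least $1-2^{-\delta w}$, a triangle $abc$ filled with weight $w$ has no rooted drawing on $S$ that maps $a,b,c$ to these three points respectively.
\end{lemma}
\begin{proof}
List the points of $S$ inside the triangle as $q_1,\dots,q_r$ in angular order around $a$, from $ac$ towards $ab$, breaking ties arbitrarily. Let $t_0:=0$. Let $t_i$ be the least $t\leq r$ such that $G_i$ has a rooted drawing on $\{q_{t_{i-1}+1},\dots,q_t\}$, where $t_i:=\infty$ if there is no such $t$ or if $t_{i-1}=\infty$. Call $i$ \define{cheap} if $t_i$ is finite and $t_i-t_{i-1}\leq N$. Given $G_1,\dots,G_{i-1}$, the index $i$ is cheap with probability at most $\delta/6$.

In a drawing as in the statement, $G_1,\dots,G_w$ lie in disjoint sectors at $a$, in this order. By induction, $t_i$ is at most the largest index of a point used by $G_i$. So $t_w\leq r<(1-\delta)wN$, and at least $j:=\lceil\delta w\rceil$ indices are cheap. This has probability at most $\binom wj(\delta/6)^j\leq(e/6)^j\leq2^{-\delta w}$.
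\end{proof}

\subsection{Rough Paths}\label{sec:rough}

A set $\Pi\subseteq\RR^2$ \define{$\eps$-follows} a sequence $\alpha\in\RR^\ell$ if there are points $\pi_0,\dots,\pi_\ell\in\Pi$ such that
\begin{align}\label{eq:follow}
\sum_{t=1}^{\ell}\big\|\pi_t-\pi_{t-1}-(1,\alpha_t)\big\|_1\leq\eps\ell\;.
\end{align}
The aim of this subsection is the following lemma. It is important that $\eps$ does not depend on $J$.

\begin{lemma}\label{lem:rough}
There exist an integer $M\geq4$ and a real $\eps\in(0,1)$ with the following property. For every integer $J\geq1$ and $\ell:=M^J$, there is a random sequence $\alpha\in[-\frac12,\frac12]^\ell$ such that every finite set $\Pi\subseteq\RR^2$ $\eps$-follows $\alpha$ with probability at most $|\Pi|/(2^J\ell)$.
\end{lemma}

Let $M\geq4$ and $\ell=M^J$. A \define{block} is an interval $I=[s,s+L]\subseteq[0,\ell]$ whose length $|I|=L$ belongs to $\{1,M,\dots,M^J\}$ and divides $s$. Its \define{steps} are the integers $s+1,\dots,s+L$. A block is \define{proper} if $L>1$. In this case it splits into $M$ blocks $I_1,\dots,I_M$ of length $L/M$, from left to right, called its \define{children}. For a function $E:\{0,\dots,\ell\}\to\RR$, the \define{chord} of $E$ on $I$ is the affine function that agrees with $E$ at both ends of $I$. Let \define{$\dev_E(I)$} be the maximum distance between $E$ and this chord at an integer of $I$.

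We first show that a function of small variation is very close to its chord on most blocks. This is a discrete form of the familiar square-sum estimate for the $\beta$-numbers of \citet{Jones}, and the proof uses a Calder\'on--Zygmund decomposition.

\begin{lemma}\label{lem:flat}
Let $\gamma,\eta\in(0,1]$, and suppose that $\sum_{t=1}^\ell|E(t)-E(t-1)|\leq\eta\ell$. Then the proper blocks $I$ with $\dev_E(I)>\gamma|I|$ have total length at most $(J+24M\gamma^{-2})\,\eta\ell$.
\end{lemma}
\begin{proof}
Let $\mathcal{Q}$ be the set of maximal blocks $Q$ on which the total variation of $E$ exceeds $|Q|$. These blocks have total length at most $\eta\ell$, and $[0,\ell]\notin\mathcal{Q}$. By maximality, the variation on each $Q\in\mathcal{Q}$ is at most $M|Q|$. Let $E'$ be obtained by replacing $E$ by its chord on each $Q\in\mathcal{Q}$, and let $g_t:=E'(t)-E'(t-1)$. Then $|g_t|\leq M$ and $\sum_t|g_t|\leq\eta\ell$, so $\sum_tg_t^2\leq M\eta\ell$. Also, $|E-E'|\leq2M|Q|$ on $Q$.

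Set aside the proper blocks that are contained in a member of $\mathcal{Q}$. They have total length at most $J\eta\ell$. Also set aside the blocks $I$ that contain some $Q\in\mathcal{Q}$ with $|I|<4M|Q|/\gamma$. Summing a geometric series for each $Q$, they have total length at most $8M\eta\ell/\gamma$. On any remaining proper block $I$, the functions $E$ and $E'$ agree at the ends and differ by at most $\gamma|I|/2$. So if $\dev_E(I)>\gamma|I|$, then $\dev_{E'}(I)>\gamma|I|/2$.

Let $g_I$ be the mean of $g_t$ over the steps of $I$. For proper $I$, let
\[v(I):=\sum_{i=1}^M|I_i|\,(g_{I_i}-g_I)^2=\sum_{i=1}^M|I_i|\,g_{I_i}^2-|I|\,g_I^2\;.\]
By telescoping, $\sum_Iv(I)\leq\sum_tg_t^2\leq M\eta\ell$. By Cauchy--Schwarz, at the ends of the children of $I$ the function $E'$ is within $\sqrt{|I|v(I)}$ of its chord on $I$. Hence $\dev_{E'}(I)\leq\sqrt{|I|v(I)}+\max_i\dev_{E'}(I_i)$, and
\[\frac{\dev_{E'}(I)^2}{|I|}\leq2v(I)+\frac2M\sum_{i=1}^M\frac{\dev_{E'}(I_i)^2}{|I_i|}\;.\]
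Sum this over all proper blocks. Since $M\geq4$ and blocks of length $1$ have deviation $0$, we obtain $\sum_I\dev_{E'}(I)^2/|I|\leq4M\eta\ell$. So the blocks with $\dev_{E'}(I)>\gamma|I|/2$ have total length at most $16M\eta\ell/\gamma^2$. The lemma follows by adding the three bounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rough}]
Let $A:=10^5$. Since $4\sqrt{11/A}<\frac18$, taking $M$-th roots shows that every sufficiently large $M$ satisfies
\begin{align}\label{eq:M}
2000\,\Big(\frac{4}{M-2}\Big)^{M-2}\Big(\frac{11}{A}\Big)^{(M-5)/2}\leq(8M)^{-M}\;.
\end{align}
Fix an odd such $M$ with $M>A$. Let $\kappa>0$ be sufficiently small in terms of $A$ and $M$. Put $\eps:=\kappa^2$ and $\beta:=A^{-1}\sqrt{\kappa/J}$.

For each proper block $I$ and each even $i\in[M]$, choose $\xi_{I,i}\in[A]$ uniformly and independently. Let $\phi_I:\RR\to\RR$ be the continuous function that vanishes outside $I$, is affine on each child of $I$, and equals $\beta|I_i|\,\xi_{I,i}$ on $I_i$ for each even $i$. Let $Y:=\sum_I\phi_I$ and $\sigma_t:=Y(t)-Y(t-1)$. Define $\alpha_t$ to be the point of $[-\frac12,\frac12]$ closest to $\sigma_t$.

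This truncation has little effect. Fix all the $\xi_{I,i}$ and choose $t\in[\ell]$ uniformly. The slope of $\phi_I$ is constant on each child of $I$, has mean zero on $I$, and is at most $\beta A$ in absolute value. So $\sigma_t$ is a sum of $J$ martingale differences, each bounded by $\beta A$. By Azuma's inequality, $|\sigma_t|\geq x$ with probability at most $2e^{-x^2/(2\kappa)}$, and integrating shows that the mean of $\sigma_t^4$ is at most $16\kappa^2$. Since $|\sigma_t-\alpha_t|\leq8\sigma_t^4$, every outcome satisfies
\begin{align}\label{eq:clip}
\sum_{t=1}^\ell|\sigma_t-\alpha_t|\leq128\kappa^2\ell\;.
\end{align}

Next we describe when a sequence of points reproduces the shape of $\phi_I$. Let $I$ be a proper block whose children have length $L'$. The \define{$I$-coordinates} of a point $(x,y)$ are $\tilde x:=x/L'$ and $\tilde y:=y/(\beta L')$. For $v=(v_0,v_1,v_2)\in\ZZ^3$ and $i\in[M]$, let $\Omega^I_{v,i}$ be the set of points such that:
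\begin{enumerate}[label=\upshape\textbf{M\arabic{enumi}}, ref=\upshape\textbf{M\arabic{enumi}}]
\item\label{M1} $|\tilde x-v_0-i|<2$, and
\item\label{M2} if $i$ is even, then $|\tilde y-v_1-v_2(\tilde x-v_0)/M-\xi_{I,i}|\leq5$.
\end{enumerate}
A sequence of points $(\pi_t)$ \define{matches} $I$ if there is $v\in\ZZ^3$ such that $\pi_t\in\Omega^I_{v,i}$ for every $i\in[M]$ and every step $t$ of $I_i$. The \define{score} of the sequence on a block is defined by $\score(I):=1$ if $|I|=1$, and otherwise
\[\score(I):=c_I\prod_{i=1}^M\score(I_i)^{1/M},\qquad\text{where }c_I:=\begin{cases}4&\text{if the sequence matches }I,\\1/(2M)&\text{otherwise.}\end{cases}\]
Note that $\score(I)$ depends only on the points indexed by the steps of $I$, and on the variables $\xi_{I',i}$ with $I'\subseteq I$.

\begin{claim}\label{cl:high}
Every sequence satisfying \eqref{eq:follow} has score at least $2^J$ on $[0,\ell]$.
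\end{claim}
\begin{proof}
Write $\pi_t=(x_t,y_t)$, and let $E_1(t):=x_t-t$ and $E_2(t):=y_t-Y(t)$. By \eqref{eq:follow} and \eqref{eq:clip}, each of these functions has total variation at most $129\kappa^2\ell$. Call a proper block $I=[s,s+L]$, with $L':=L/M$, \define{good} if its steps contribute at most $L'$ to the sum in \eqref{eq:follow}, and both $\dev_{E_1}(I)$ and $\dev_{E_2}(I)$ are at most $\beta L'$. Apply Markov's inequality to the blocks of each length, and Lemma~\ref{lem:flat} with $\gamma=\beta/M$. The proper blocks that are not good have total length at most
\[JM\kappa^2\ell+2\big(J+24M^3A^2J/\kappa\big)\cdot129\kappa^2\ell\leq\frac{J\ell}{\log(8M)}\;,\]
where the inequality holds for all $J$ because $\kappa$ is small.

We show that the sequence matches every good block $I$. Let $v_0:=\lfloor x_s/L'\rfloor$. For each step $t$ of $I$ we have $|x_t-x_s-(t-s)|\leq L'$, which gives \ref{M1}. Let $w_1:=(x_{s+L}-x_s)/L$ and $w_2:=(y_{s+L}-y_s)/L$. Then $|w_2|\leq\frac12+\frac1M\leq1-\frac1M\leq w_1$. Let $Y_I:=\sum_{I'\subseteq I}\phi_{I'}$. This function vanishes at the ends of $I$, and $Y-Y_I$ is affine on $I$. So the two deviation bounds say that
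\[|x_t-x_s-w_1(t-s)|\leq\beta L'\quad\text{and}\quad|y_t-y_s-w_2(t-s)-Y_I(t)|\leq\beta L'\;.\]
Furthermore, $0\leq Y_I-\phi_I\leq\beta AL'/(M-1)\leq\beta L'$. Hence, if $i$ is even and $t$ is a step of $I_i$, then
\[\Big|y_t-y_s-\frac{w_2}{w_1}(x_t-x_s)-\beta L'\xi_{I,i}\Big|\leq3\beta L'\;.\]
In $I$-coordinates, this reads $|\tilde y_t-\lambda_1-\lambda_2(\tilde x_t-v_0)/M-\xi_{I,i}|\leq3$ for reals $\lambda_1,\lambda_2$ that do not depend on $i$ or $t$. Since $|\tilde x_t-v_0|\leq2M$, rounding $\lambda_1,\lambda_2$ to the nearest integers $v_1,v_2$ gives \ref{M2}.

Therefore $\score([0,\ell])=\prod_Ic_I^{|I|/\ell}\geq4^J(8M)^{-J/\log(8M)}=2^J$.
\end{proof}

For a finite set $\Pi$, let $\Phi(I,\Pi)$ be the maximum score on $I$ of a sequence of points of $\Pi$, where $\Phi(I,\varnothing):=0$.

\begin{claim}\label{cl:low}
$\Ex\,\Phi(I,\Pi)\leq|\Pi|/|I|$ for every block $I$ and every finite set $\Pi$.
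\end{claim}
\begin{proof}
We use induction on $|I|$, the case $|I|=1$ being trivial. Let $I$ be proper, and abbreviate $\Pi_{v,i}:=\Pi\cap\Omega^I_{v,i}$. We first show that
\begin{align}\label{eq:tuples}
\sum_{v\in\ZZ^3}\ \prod_{i=1}^M\Ex\,|\Pi_{v,i}|\leq\Big(\frac{|\Pi|}{8M}\Big)^M.
\end{align}
Fix $v$, and let $n_i$ be the number of points of $\Pi$ that satisfy \ref{M1} for $i$. Then $\sum_in_i\leq4|\Pi|$. For even $i$, a point satisfies \ref{M2} for at most $11$ values of $\xi_{I,i}$, so $\Ex\,|\Pi_{v,i}|\leq11n_i/A$. By the AM--GM inequality, the product of the factors with $i\notin\{2,M-1\}$ is at most
\[\Big(\frac{4|\Pi|}{M-2}\Big)^{M-2}\Big(\frac{11}{A}\Big)^{(M-5)/2}.\]
For the other two factors, fix $\xi_{I,2}$, $\xi_{I,M-1}$ and two points $q,q'\in\Pi$. We count the vectors $v$ with $q\in\Omega^I_{v,2}$ and $q'\in\Omega^I_{v,M-1}$. By \ref{M1}, there are at most $4$ choices for $v_0$, and the $\tilde x$-coordinates of $q$ and $q'$ differ by more than $M-7\geq M/2$. Subtracting the two instances of \ref{M2} leaves at most $41$ choices for $v_2$. There are then at most $11$ choices for $v_1$. Thus $\sum_v|\Pi_{v,2}||\Pi_{v,M-1}|\leq2000|\Pi|^2$. Taking expectations and using \eqref{eq:M} proves \eqref{eq:tuples}.

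Distinguishing whether or not an optimal sequence matches $I$,
\[\Phi(I,\Pi)^M\leq(2M)^{-M}\prod_{i=1}^M\Phi(I_i,\Pi)+4^M\sum_{v\in\ZZ^3}\ \prod_{i=1}^M\Phi(I_i,\Pi_{v,i})\;.\]
In each product the factors are independent. Moreover, the set $\Pi_{v,i}$ is independent of the variables that define the score on $I_i$. So by induction and \eqref{eq:tuples},
\[\Ex\big[\Phi(I,\Pi)^M\big]\leq(2M)^{-M}\Big(\frac{M|\Pi|}{|I|}\Big)^M+\Big(\frac{4M}{|I|}\Big)^M\Big(\frac{|\Pi|}{8M}\Big)^M\leq\Big(\frac{|\Pi|}{|I|}\Big)^M.\]
The claim follows from Jensen's inequality.
\end{proof}

If $\Pi$ $\eps$-follows $\alpha$, then $\Phi([0,\ell],\Pi)\geq2^J$ by Claim~\ref{cl:high}. By Claim~\ref{cl:low} and Markov's inequality, this has probability at most $|\Pi|/(2^J\ell)$.
\end{proof}

\subsection{Layouts}\label{sec:layouts}

Fix a stacked triangulation \define{$T$} with $103$ vertices. It has $F:=201$ inner faces. Number the sides of each inner face by $1,2,3$. A \define{slot} is a pair $(f,s)$, where $f$ is an inner face and $s\in[3]$. For an integer $Z\geq3F$, a \define{$Z$-weighting} is a vector $z=(z_{f,s})$ of positive integers, indexed by the slots, with sum $Z$. Let $D:=\lceil\ln^2Z\rceil$.

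\begin{definition}\label{def:layout}
Let $S$ be a finite point set, let $U>0$, and let $z$ be a $Z$-weighting. A \define{$(z,U)$-layout} in $S$ consists of a rooted drawing of $T$, pairwise disjoint sets $C_{f,s}\subseteq S$ called \define{cores}, and sets $K_{f,s}\subseteq S$ called \define{kernels}, such that:
\begin{enumerate}[label=\upshape\textbf{L\arabic{enumi}}, ref=\upshape\textbf{L\arabic{enumi}}]
\item\label{L1} $C_{f,s}$ lies inside $f$, and for each $r\in K_{f,s}$, the triangle spanned by $r$ and side $s$ of $f$ has all of $C_{f,s}$ inside it and no point of any other core,
\item\label{L2} for every set $X$ of slots, $\sum_{(f,s)\in X}|C_{f,s}|$ differs from $U\sum_{(f,s)\in X}z_{f,s}$ by at most $U/4$,
\item\label{L3} at most $4FU/D$ points of $S$ are in no core, and
\item\label{L4} every kernel has at least $U/D^2$ points.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:layout}
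Let $Z$ be sufficiently large. Then for every finite point set $S$ and every $U>0$, the proportion of $Z$-weightings $z$ for which $S$ has a $(z,U)$-layout is at most $Z^{-2}$.
\end{lemma}
\begin{proof}
All asymptotic notation in this proof refers to $Z\to\infty$, uniformly in $S$ and $U$. Let $\mathcal{Z}$ be the set of weightings that have a layout, and fix one layout for each. Note that $|\mathcal{Z}|\leq Z^{3F}$. We may assume that $\mathcal{Z}\neq\varnothing$, so $ZU/2\leq|S|\leq2ZU$ by \ref{L2} and \ref{L3}. We begin by taking two samples from $S$.

By \ref{L4}, a sample of $ZD^3$ independent uniform points of $S$ misses a given kernel with probability at most $e^{-D/2}=Z^{-\omega(1)}$. So there is a set $R^*\subseteq S$ of size at most $Z^{1+o(1)}$ that meets every kernel of every chosen layout.

Let $R$ consist of $t:=\lceil Z\ln^{3/2}Z\rceil$ independent uniform points of $S$. Let $z,z'\in\mathcal{Z}$, and let $X$ be a set of slots on which $z$ has a larger sum than $z'$. By \ref{L2}, at least $U/2$ points lie in a core indexed by $X$ in the layout of $z$, but not in the layout of $z'$. The probability that $R$ misses all of these points is at most $e^{-t/(4Z)}=Z^{-\omega(1)}$. So with probability $1-o(1)$, the set $R$ contains such a point for every choice of $z,z',X$. By \ref{L3}, for each $z\in\mathcal{Z}$, the probability that some point of $R$ is in no core of the layout of $z$ is at most $8Ft/(ZD)=o(1)$. Hence we can fix $R$ with the first property, and such that $R$ is covered by the cores for all $z$ in a set $\mathcal{Z}'\subseteq\mathcal{Z}$ with $|\mathcal{Z}'|\geq|\mathcal{Z}|/2$.

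Choose $z\in\mathcal{Z}'$ uniformly at random. For $q\in R$, let $(\tau(q),Y(q))$ be the slot whose core contains $q$, and let $A_s:=Y^{-1}(s)$. By the choice of $R$, the pair $(\tau,Y)$ determines $z$, and $\tau$ alone determines the sum $z_{f,1}+z_{f,2}+z_{f,3}$ for every face $f$. At most $Z^{2F}$ weightings have the same such sums. Therefore
\begin{align}\label{eq:ent1}
\Ent(\tau)+\Ent(Y\mid\tau)=\log|\mathcal{Z}'|\quad\text{and}\quad\Ent(Y\mid\tau)\leq2F\log Z\;.
\end{align}

Now fix $s\in[3]$. We count the possible values of $(\tau,A_s)$. For each face $f$, choose a point $r_f\in R^*\cap K_{f,s}$. There are at most $|R^*|^F$ possibilities for these points. By \ref{L1}, $(\tau,A_s)$ is determined by which points of $R$ are inside each of $2F$ triangles: the faces $f$, and the triangles spanned by $r_f$ and side $s$ of $f$. A point $q$ is inside a triangle $abc$ exactly when the orientation determinants of $(a,b,q)$, $(b,c,q)$ and $(c,a,q)$ are non-zero and have the same sign. Once the points $r_f$ are fixed, we have at most $6Ft$ such determinants. Each is a polynomial of degree at most $2$ in the $206=F+5$ coordinates of the vertices of $T$. By Theorem~\ref{thm:signs}, $(\tau,A_s)$ takes at most $|R^*|^F(600t)^{F+5}$ values, so
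\begin{align}\label{eq:ent2}
\Ent(\tau,A_s)\leq(2F+5+o(1))\log Z\;.
\end{align}

On the other hand, Lemma~\ref{lem:entropy} and \eqref{eq:ent1} give
\[\sum_{s=1}^3\Ent(\tau,A_s)\geq3\,\Ent(\tau)+\tfrac{11}{7}\,\Ent(Y\mid\tau)\geq3\log|\mathcal{Z}'|-\tfrac{10}{7}\cdot2F\log Z\;.\]
Comparing this with \eqref{eq:ent2}, we obtain $\log|\mathcal{Z}'|\leq(3F+5-\frac{F}{21}+o(1))\log Z$. Since $F/21>9$, it follows that $|\mathcal{Z}|\leq Z^{3F-4}$ for large $Z$. The number of $Z$-weightings is $\binom{Z-1}{3F-1}\geq Z^{3F-2}$, which proves the lemma.
\end{proof}

\subsection{\boldmath Constructing $G'$}\label{sec:construct}

We first fix the absolute constants. Let $M$ and $\eps$ be given by Lemma~\ref{lem:rough}. Recall that $D=\lceil\ln^2Z\rceil$, and define
\[\delta:=\frac{\eps}{100(ZD+3F)}\;.\]
Fix $Z$ large enough that Lemma~\ref{lem:layout} applies, $D\geq20/\eps$, and $Z^{-2}\leq\delta/12$.

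From now on, $n$ is sufficiently large in terms of these constants, and asymptotic notation refers to $n\to\infty$. Let
\[J:=\lceil\sqrt{\log n}\rceil,\qquad\ell:=M^J,\qquad k:=J^3,\qquad\Lambda:=2k^2\ell,\qquad W:=(ZD+3F)\Lambda\;.\]
Note that $\delta W=\eps\Lambda/100$.

Let $G$ be a random stacked triangulation with $m\geq k$ vertices. Start with $T$, and stack a vertex $p_f$ in each inner face $f$. Choose a $Z$-weighting $z$ uniformly at random. Then define \define{$G'$} by doing the following for each slot $(f,s)$, where $ab$ denotes side $s$ of $f$. All random choices are independent, and all fillings use $G$.
\begin{enumerate}[label=\upshape\textbf{G\arabic{enumi}}, ref=\upshape\textbf{G\arabic{enumi}}]
\item\label{G1} Stack $(k\ell+1)m$ vertices one after another, the first in $abp_f$, and each later one in the face formed by $a$, $b$ and its predecessor. These vertices form a path, called the \define{spine}. Let $x$ be the last of them. Starting from $x$, split the spine into subpaths $X_0,X_1,\dots,X_{k\ell}$ of $m$ vertices each.
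\item\label{G2} Let $(\alpha_1,\dots,\alpha_{k\ell})$ be the concatenation of $k$ independent copies of the random sequence from Lemma~\ref{lem:rough}. For $t\in[k\ell]$, let $yy'$ be the edge of the spine between $X_{t-1}$ and $X_t$. Fill the face $ayy'$ with weight $w_t:=\lfloor k(1+\alpha_t)\rfloor$, and fill the face $byy'$ with weight $2k-w_t$. These are the \define{side faces} of the slot, and their total weight is $\Lambda$.
\item\label{G3} Fill the face $abx$ with weight $z_{f,s}D\Lambda$.
\end{enumerate}
The filled faces have disjoint interiors. Each has weight at least $k/3$, and their total weight is $W$. Hence $G'$ is a stacked triangulation with exactly $m':=103+F+3F(k\ell+1)m+W(m+1)$ vertices. Each of $103+F$, $3F(k\ell+1)m$ and $W$ is at most $Wm/k$. Since $k\geq9/\delta$,
\begin{align}\label{eq:size}
Wm\leq m'\leq(1+\delta/3)Wm\;.
\end{align}

\subsection{\boldmath Hardness of $G'$}

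\begin{lemma}\label{lem:step}
Suppose that $G$ is $N$-hard, where $k\leq m\leq n/W$ and $0<N\leq2^{J/2}m$. Then $G'$ is $(1+\delta)WN$-hard.
\end{lemma}
\begin{proof}
Fix a set $S$ with $|S|\leq(1+\delta)WN$. Then $|S|\leq2^{J/2+1}Wm\leq n^2$.

Call a rooted drawing of $G'$ on $S$ \define{full} if every face that was filled with weight $w$ has at least $(1-\delta)wN$ points of $S$ inside. Condition on all the weights, and apply Lemma~\ref{lem:fill} to each filled face and each position of its corners. The probability that $G'$ has a rooted drawing on $S$ that is not full is at most $W|S|^32^{-\delta k/3}\leq2^{7J^2-\delta J^3/3}=o(1)$.

Consider a full drawing and a set of filled faces of total weight $w$. At least $wN-\eps\Lambda N/100$ points of $S$ are inside these faces. Moreover, the number of points of $S$ that are not inside any of the other filled faces is at most
\begin{align}\label{eq:tight}
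(1+\delta)WN-(1-\delta)(W-w)N\leq wN+\eps\Lambda N/50\;.
\end{align}
For a slot $(f,s)$, with $a,b,x$ as in \ref{G1}, let $C_{f,s}$ be the set of points of $S$ inside $abx$. Let $K_{f,s}$ be the set of points $r\in S$ such that $r$ is inside $abp_f$ and $x$ is inside $abr$.

\begin{claim}\label{cl:kernel}
With probability $1-o(1)$, every full drawing satisfies $|K_{f,s}|\geq\eps\Lambda N/20$ for every slot.
\end{claim}
\begin{proof}
Fix a slot $(f,s)$, and fix non-collinear positions in $S$ for its vertices $a,b,x$. Let $S^+$ be the set of points of $S$ that lie strictly on the same side of the line $ab$ as $x$. For $q\in S^+$, let $\theta_a(q):=\angle baq$ and $\theta_b(q):=\angle abq$. For $q,r\in S^+$, the point $q$ is inside $abr$ if and only if $\theta_a(q)<\theta_a(r)$ and $\theta_b(q)<\theta_b(r)$. Define the disjoint sets
\begin{align*}
S_a&:=\{q\in S^+:\theta_a(q)>\theta_a(x),\ \theta_b(q)\leq\theta_b(x)\}\;,\\
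S_b&:=\{q\in S^+:\theta_b(q)>\theta_b(x),\ \theta_a(q)\leq\theta_a(x)\}\;.
\end{align*}
For $r\in S^+$, let $n_a(r)$ be the number of $q\in S_a$ with $\theta_a(q)<\theta_a(r)$. Define $n_b(r)$ symmetrically, and let
\[\pi(r):=\frac{1}{2kN}\big(n_a(r)+n_b(r),\ n_a(r)-n_b(r)\big)\;.\]
The map $\pi$ does not depend on $G'$. Let $\mathcal{E}$ be the event that there are $m$-element sets $X_0,\dots,X_{k\ell}\subseteq S^+$ such that every choice of points $r_t\in X_t$ satisfies
\begin{align}\label{eq:event}
\sum_{t=1}^{k\ell}\big\|\pi(r_t)-\pi(r_{t-1})-(1,\alpha_t)\big\|_1\leq\eps k\ell/2\;.
\end{align}

We first show that $\mathcal{E}$ occurs if some full drawing has $a,b,x$ in the fixed positions and has $|K_{f,s}|<\eps\Lambda N/20$. Take the sets $X_t$ from \ref{G1}, and let $r_t\in X_t$. Put
\[d^a_t:=n_a(r_t)-n_a(r_{t-1})-kN(1+\alpha_t)\quad\text{and}\quad d^b_t:=n_b(r_t)-n_b(r_{t-1})-kN(1-\alpha_t)\;.\]
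Both angles increase along the spine from $x$ towards $p_f$. So the points counted by $n_a(r_{k\ell})$ and $n_b(r_{k\ell})$ are inside $abp_f$ and not inside $abx$. Applying \eqref{eq:tight} to the side faces of the slot gives
\[\sum_t\big(d^a_t+d^b_t\big)\leq n_a(r_{k\ell})+n_b(r_{k\ell})-\Lambda N\leq\eps\Lambda N/50\;.\]
A point $q\in S$ inside the $t$-th side face at $a$ satisfies $\theta_a(x)\leq\theta_a(r_{t-1})<\theta_a(q)<\theta_a(r_t)$. Hence it either belongs to $K_{f,s}$ or is counted by $n_a(r_t)-n_a(r_{t-1})$. The same holds at $b$. The drawing is full, and the rounding in \ref{G2} loses at most $N$ for each $t$. So the negative parts of all the numbers $d^a_t$ and $d^b_t$ sum to at most
\[k\ell N+\delta\Lambda N+|K_{f,s}|\leq\Big(\frac1{2k}+\delta+\frac\eps{20}\Big)\Lambda N\leq\eps\Lambda N/10\;.\]
Therefore $\sum_t(|d^a_t|+|d^b_t|)\leq(\frac1{50}+\frac2{10})\eps\Lambda N\leq\eps\Lambda N/4$. The $t$-th term of \eqref{eq:event} is at most $(|d^a_t|+|d^b_t|)/(kN)$, and $\Lambda=2k^2\ell$. So \eqref{eq:event} holds.

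We now bound the probability of $\mathcal{E}$. Let $P$ consist of $\lfloor2^J\ell/16\rfloor$ independent uniform points of $S^+$, chosen independently of $G'$. Since $|S|/m\leq2^{J/2+1}W=\bigo(2^{J/2}J^6\ell)$, the set $P$ misses a given $m$-element subset of $S^+$ with probability at most $\exp(-\Omega(2^{J/2}/J^6))$. Also, $k\ell+1=2^{\bigo(J)}$. Thus, given any outcome in $\mathcal{E}$, with probability at least $\frac12$ the set $P$ meets every $X_t$. In that case, by \eqref{eq:event}, the set $\pi(P)$ $\eps$-follows at least half of the $k$ sequences in \ref{G2}. For fixed $P$, these $k$ events are independent, and each has probability at most $\frac1{16}$ by Lemma~\ref{lem:rough}. So $\mathcal{E}$ has probability at most $2\cdot2^k16^{-k/2}=2^{1-k}$.

There are at most $3Fn^6$ choices for the slot and the three positions, and $3Fn^62^{1-k}=o(1)$. The claim follows.
\end{proof}

Consider a full drawing in which $|K_{f,s}|\geq\eps\Lambda N/20$ for every slot, and let $U:=D\Lambda N$. We check that the drawing of $T$, with the sets $C_{f,s}$ and $K_{f,s}$, is a $(z,U)$-layout.
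\begin{itemize}
\item If $r\in K_{f,s}$, then the triangle $abr$ contains $abx$ and is contained in $abp_f$. This gives \ref{L1}.
\item Apply \eqref{eq:tight} and the lower bound preceding it to any set of the faces filled in \ref{G3}. Since $\eps\Lambda N/50\leq U/4$, this gives \ref{L2}.
\item Apply \eqref{eq:tight} to the set of all side faces. At most $(3F+1)\Lambda N\leq4FU/D$ points are in no core, which is \ref{L3}.
\item Since $D\geq20/\eps$, each kernel has at least $\Lambda N/D=U/D^2$ points, which is \ref{L4}.
\end{itemize}
By Lemma~\ref{lem:layout}, $S$ has a $(z,U)$-layout with probability at most $Z^{-2}\leq\delta/12$. Altogether, $G'$ has a rooted drawing on $S$ with probability at most $\delta/12+o(1)\leq\delta/6$.
\end{proof}

It remains to iterate Lemma~\ref{lem:step}, and to remove the restriction on the outer face.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $G_0$ be any stacked triangulation with $m_0:=k$ vertices. It is $N_0$-hard for $N_0:=k/2$. Let $r:=\lfloor J/(8\log M)\rfloor$. For $0\leq i<r$, let $G_{i+1}:=G_i'$, $m_{i+1}:=|G_{i+1}|$ and $N_{i+1}:=(1+\delta)WN_i$. Both $k$ and $2W$ are at most $M^{2J}$. So by \eqref{eq:size}, for every $i\leq r$,
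\[k\leq m_i\leq M^{2J(r+1)}\leq\sqrt n\leq n/W\qquad\text{and}\qquad\tfrac12(1+\delta/2)^i\leq N_i/m_i\leq2^i\leq2^{J/2}\;.\]
Hence Lemma~\ref{lem:step} applies at every step, and $G_r$ is $N_r$-hard.

Let $w:=\lfloor(n-4)/(2m_r+2)\rfloor$, so that $wm_r\geq n/3$ and $w\geq\sqrt n/3$. Take a plane $K_4$, and fill two of its inner faces with weight $w$ using $G_r$. Stack further vertices in the third inner face to obtain a random stacked triangulation $H$ with exactly $n$ vertices. In any drawing of $H$, rooted or not, the outer face is a face of $H$, and so it belongs to at most one of the two fillings. The other filled triangle receives a rooted drawing.

Let $S$ be any set of fewer than $(1-\delta)wN_r$ points. Then $|S|\leq n^2$. By Lemma~\ref{lem:fill}, $H$ has a drawing on $S$ with probability at most $2n^62^{-\delta w}<1$. So $S$ is not universal for the $n$-vertex stacked triangulations. Therefore
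\[u_3(n)\geq(1-\delta)wN_r\geq\frac{n}{12}\,(1+\delta/2)^r=n\,2^{\Omega(\sqrt{\log n})}\;.\qedhere\]
\end{proof}

Theorem~\ref{thm:tight} follows from Theorem~\ref{thm:lower}, Theorem~\ref{thm:BCDE} and Lemma~\ref{lem:intervals}.

\section{Geometric Graphs and Superpatterns}\label{sec:geometric}

The graphs used to prove Theorem~\ref{thm:lower} are connected. So if a geometric graph contains a drawing of each of them, then the lower bound applies to its set of non-isolated vertices.

\begin{corollary}
Every geometric graph that is universal for the $n$-vertex planar graphs of treewidth at most $3$ has $n\,2^{\Omega(\sqrt{\log n})}$ vertices and $n\,2^{\Omega(\sqrt{\log n})}$ edges.
\end{corollary}

By comparison, $\bigo(n)$ vertices and $\bigo(n\log n)$ edges suffice if the geometry is dropped~\cite{KKKW}, or if the treewidth is $1$~\cite{FHT}.

Theorem~\ref{thm:BCDE} also transfers our lower bound to permutations. Together with Lemma~\ref{lem:intervals}, this gives the following.

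\begin{corollary}
The shortest permutation that contains every $213$-avoiding permutation of length $n$ has length $n\,2^{\Theta(\sqrt{\log n})}$.
\end{corollary}

Several subclasses of the planar graphs do have universal point sets of linear size. Any $n$ points in general position are universal for the $n$-vertex outerplanar graphs~\cite{GMPP}, and $2n-2$ suitable points are universal for the bipartite and the subcubic planar graphs~\cite{FSSS}. Our construction relies on two adjacent vertices that dominate a long path, which forces both treewidth $3$ and large degree. This leaves two boundary cases.

\begin{problem}
Is there a universal set of $\bigo(n)$ points for the $n$-vertex graphs of treewidth at most $2$? Is there one for the $n$-vertex planar graphs of maximum degree $\Delta$, for each fixed $\Delta$?
\end{problem}

\end{document}
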